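# Nesterenko's theorem for Drinfeld modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be the parameter at infinity on the Drinfeld upper half-plane $\Omega$, and let $E,g,h$ be Gekeler's quasi-modular forms. We prove that, for every $z\in\Omega$, at least three of $u(z),E(z),g(z),h(z)$ are algebraically independent over $\mathbb F_q(\theta)$. This was conjectured by Bosser and Pellarin. We also prove the corresponding statement at every finite place. The proof rests on Pellarin's deformation of $E$ and needs no multiplicity estimate.

## 1. Introduction

Let $q$ be any prime power. Put $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$, with $|\theta|=q$. Let $\mathbb C_\infty$ be the completed algebraic closure of $K_\infty$, and let $\Omega=\mathbb C_\infty\setminus K_\infty$. Let $e_C$ be the Carlitz exponential, with kernel $\tilde\pi A$, and put $u(z)=1/e_C(\tilde\pi z)$. Gekeler's functions $E,g,h$ generate the ring of quasi-modular forms for $\mathrm{GL}_2(A)$, and they have expansions in $A[[u]]$. Put $\Delta=-h^{q-1}$ and $j=g^{q+1}/\Delta$.

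Nesterenko [N] proved that at least three of $e^{2\pi iz},E_2(z),E_4(z),E_6(z)$ are algebraically independent, for every $z$ in the complex upper half-plane. Bosser and Pellarin [BP1, §1] conjectured the analogue for $u,E,g,h$; compare also [D, Conjecture 1].

### Previous results

- For $0<|u|<q^{-1/(q-1)}$, Ably, Denis and Recher [ADR] proved that $u$ and $j$ are not both algebraic. Dion [D] proved the same for $j$ and $\Delta$.
- Chang and Papanikolas [CP], extending work of Thiery [T], found the transcendence degree of the periods and quasi-periods of every Drinfeld module over $\overline K$. See [CG, MN] for recent developments. This applies when $j(z)$ is algebraic. At such points $E,g,h$ contribute transcendence degree at most two, and $u(z)$ is not among the numbers treated.
- Multiplicity estimates for isobaric polynomials in $E,g,h$ were proved in [P1, BP2]. Pellarin [P1, §1] identifies two obstacles to Nesterenko's method. The coefficients of $u$-expansions grow exponentially, and the hyperderivatives do not readily give the multiplicity estimate that the method needs.

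To my knowledge the conjecture has remained open.

### New results

**Theorem 1.**

(a) *For every $z_0\in\Omega$,*
$$\operatorname{trdeg}_K K\big(u(z_0),E(z_0),g(z_0),h(z_0)\big)\ge3 .$$

(b) *Let $\mathfrak p$ be a finite place of $K$, and $\mathbb C_{\mathfrak p}$ the completed algebraic closure of $K_{\mathfrak p}$. Let $u_0\in\mathbb C_{\mathfrak p}$ satisfy $0<|u_0|_{\mathfrak p}<1$. Then at least three of the values at $u_0$ of the series $u,E,g,h$ are algebraically independent over $K$.*

The bound in (a) is attained at CM points (§8).

**Corollary 2.**

(i) *If $u(z)$ is algebraic over $K$, then $E(z),g(z),h(z)$ are algebraically independent over $K$.*

(ii) *Let $\omega_1,\omega_2$ be a basis of periods of a rank two Drinfeld module over $\overline K$. Let $\eta_1,\eta_2$ be the quasi-periods attached to the biderivation $\theta\mapsto\tau$. Then $e_C(\tilde\pi\omega_1/\omega_2)$, $\omega_2/\tilde\pi$ and $\eta_2/\tilde\pi$ are algebraically independent over $K$.*

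(iii) *If $z\in\Omega$ is quadratic over $K$, then $\tilde\pi$ and $e_C(\tilde\pi z)$ are algebraically independent over $K$.*

Part (iii) is the analogue of the independence of $\pi$ and $e^\pi$.

### Method

The key idea comes from Pellarin's paper [P2]. There a single function of an extra variable $t$ produces whole families of forms, by Frobenius twisting and specialisation at $t=\theta,\theta^q,\dots$. We interpolate the $m$-th twist of his function $\boldsymbol E(z,t)$ at $m+1$ of these nodes. This gives explicit polynomials in $E,g,h$ whose small values we can estimate from both sides (§3).

If Theorem 1 failed, these polynomials would give a lower bound for every nonzero polynomial value (§4). An auxiliary function contradicts that bound (§7). Its derivatives are controlled by the recurrence for Eisenstein series and their splitting in [P2] (§5). Its height is controlled by using Carlitz polynomials in place of powers of $1/u$, which removes the exponential growth (§6).

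The design of the auxiliary function follows Nesterenko [N]. The idea of replacing a multiplicity estimate by a measure of algebraic independence is due to Philippon [Ph].

## 2. Preliminaries

Logarithms are to base $q$. Let $A^+$ be the set of monic polynomials. Put $[k]=\theta^{q^k}-\theta$, $L_k=[k]\cdots[1]$ and $L_0=1$. Let $C$ be the Carlitz module, so that $C_\theta(y)=\theta y+y^q$. Write
$$x=1/u,\qquad x_j=C_{\theta^j}(x),\qquad u_c=\frac1{C_c(x)}=\sum_{d\in A}\frac1{\tilde\pi(cz+d)}\quad(0\neq c\in A).$$
Define the hyperderivatives $D_n$ by the Taylor expansion
$$\mathcal Tf=f(z-Y/\tilde\pi)=\sum_{n\ge0}(D_nf)Y^n.$$
In particular $\mathcal Tu=u/(1-u\,e_C(Y))$.

We use the following known facts.

**(F1)** [G1] We have $E=\sum_{c\in A^+}cu_c$ and $g=1-[1]\sum_{c\in A^+}u_c^{q-1}$. Moreover
$$D_1E=E^2,\qquad D_1g=-Eg-h,\qquad D_1h=Eh .$$
By the transformation laws, the field $\mathbb C_\infty(z,E,g,h)$ is stable under $\mathrm{GL}_2(A)$.

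**(F2)** [BP1, Theorems 1 and 2] The functions $E,g,h$ are algebraically independent over $\mathbb C_\infty$. Give them the weights $2,q-1,q+1$. Then $D_n$ preserves $K[E,g,h]$ and raises weights by $2n$.

**(F3)** [G1, (6.9)] Put $\ell_0=1$ and, for $k\ge1$,
$$\ell_k=-\sum_{(c,d)\in A^2\setminus\{0\}}\big(\tilde\pi(cz+d)\big)^{1-q^k}.$$
The forms $g_k=(-1)^kL_k\ell_k$ satisfy $g_0=1$, $g_1=g$ and
$$g_k=g_{k-1}g^{q^{k-1}}-[k-1]g_{k-2}\Delta^{q^{k-2}}.$$
Equivalently, $\ell_1=-g/[1]$ and
$$\Delta^{q^j}\ell_j+g^{q^{j+1}}\ell_{j+1}+[j+2]\ell_{j+2}=0\qquad(j\ge0).\tag{1}$$

The next lemma is also known (see [BP3, §1]). We include a proof.

**Lemma 3.** *The functions $u,E,g,h$ are algebraically independent over $\mathbb C_\infty$.*

*Proof.* Otherwise, by (F2), $u$ is algebraic over $\mathbb C_\infty(z,E,g,h)$. By (F1), so is $f_a=e_C(\tilde\pi/(z-a))$ for every $a\in A$. It therefore suffices to show that these infinitely many functions are algebraically independent.

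Take a relation involving as few of them as possible. Write it as $\sum_iR_if_a^i=0$, where the $R_i$ are polynomials in the other functions involved and $R_0\not\equiv0$. Each $R_i$ is analytic near $a$. By continuity the relation holds in a punctured neighbourhood of $a$. Now $f_a$ vanishes at the points $a+1/b$, $0\ne b\in A$, which accumulate at $a$. So $R_0$ vanishes near $a$, and hence on the connected space $\Omega$. This is a contradiction. ∎

Thus
$$\mathcal R=\mathbb F_q[\theta,u,E,g,h]\subset A[[u]]$$
is a polynomial ring in five variables. We write $\deg$ for the total degree in all five, **including $\theta$**.

Put $E_k=\sum_{c\in A^+}c\,u_c^{q^k}$, so that $E_0=E$. For $\xi=\tilde\pi(cz+d)$ we have
$$\mathcal T(\xi^{1-q^k})\equiv(\xi-cY)\,\xi^{-q^k}\pmod{Y^{q^k}}.$$
This is the splitting of Eisenstein series emphasised in [P2, §1]. Summing over $(c,d)$ gives
$$\mathcal T\ell_k\equiv\ell_k-E_kY\pmod{Y^{q^k}}\qquad(k\ge1).\tag{2}$$
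Hence $L_kE_k=(-1)^{k+1}D_1g_k$ for $k\ge1$, as in [P2, Theorem 7]. In particular $h=-Eg-[1]E_1$. Induction in (F3) gives $\deg g_k\le2q^k$, so
$$L_kE_k\in\mathcal R,\qquad \deg(L_kE_k)\le3q^k\qquad(k\ge0).\tag{3}$$

### The point

Fix a point $z_0$ or $u_0$ as in Theorem 1. In case (b), normalise $|\mathfrak p|_{\mathfrak p}=q^{-\deg\mathfrak p}$. For a function or series $f$, let $v(f)$ be $-\log$ of the absolute value of its value at this point. Implied constants may depend on $q$ and on the point, but on nothing else.

We have $|v(a)|\le\deg a$ for $0\ne a\in A$. The values of $x_0,x_1,\dots$ are linearly independent over $\mathbb F_q$. There are $\lambda>0$ and $j_0$ such that
$$v(x_j)=-\lambda q^j\quad(j\ge j_0),\qquad v(x_j)>v(x_{j_0})\quad(j<j_0).\tag{4}$$
In case (b), take $j_0=0$ and $\lambda=v(u)$. In case (a), the series for $u_{\theta^j}$ gives $|x_j|\ge q^j|\tilde\pi|\operatorname{dist}(z_0,K_\infty)$. Take $j_0$ minimal with $|x_{j_0}|\ge q^2$, and use that $|C_\theta(y)|=|y|^q$ for $|y|>q$.

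## 3. Small values from Pellarin's deformation

Write $c=\sum c_n\theta^n$ with $c_n\in\mathbb F_q$. Pellarin's deformation of $E$ [P2, Corollary 5] is
$$\boldsymbol E(t)=\sum_{c\in A^+}c(t)u_c=\sum_{n\ge0}\varepsilon_nt^n,\qquad \varepsilon_n=\sum_{c\in A^+}c_nu_c .$$
The twist $\tau$ raises each $\varepsilon_n$ to the $q$-th power. For $0\le i\le m$,
$$(\tau^m\boldsymbol E)(\theta^{q^i})=\sum_n\theta^{nq^i}\varepsilon_n^{q^m}=\sum_{c\in A^+}c^{q^i}u_c^{q^m}=E_{m-i}^{q^i}.\tag{5}$$

The next lemma determines the size of $\varepsilon_n$ at the point. A related computation of orders at the cusp appears in [BP3, §3.2].

**Lemma 4.** *For large $n$, we have $v(\varepsilon_n)=\lambda q^{2n+1}/(q+1)+O(1)$.*

*Proof.* Let $V_d$ be the $\mathbb F_q$-span of the values of $x_0,\dots,x_{d-1}$. By (4), for $j\ge j_0$ all elements of $V_{j+1}\setminus V_j$ have valuation $-\lambda q^j$. We split $\varepsilon_n$ according to $d=\deg c\ge n$.

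The polynomial $\prod_{y\in V_n}(X+y)$ is additive, so its derivative is constant. The part with $d=n$ is therefore
$$\sum_{y\in V_n}\frac1{x_n+y}=\frac{\prod_{0\ne y\in V_n}y}{\prod_{y\in V_n}(x_n+y)}.$$
Its valuation is
$$\lambda q^{2n}-\lambda(q-1)\sum_{j<n}q^{2j}+O(1)=\frac{q}{q+1}\lambda q^{2n}+O(1).$$

The part with a given $d>n$ is
$$\sum_{i\ge0}(-1)^ix_d^{-i-1}\sum_{c_0,\dots,c_{d-1}\in\mathbb F_q}c_n(c_0x_0+\dots+c_{d-1}x_{d-1})^i .$$
Let $s(i)$ be the sum of the base $q$ digits of $i$. As a function on $\mathbb F_q^d$, the inner summand is a polynomial of degree at most $s(i)+1$. Its sum vanishes unless $s(i)+1\ge d(q-1)$. This forces $i+1\ge J$, where $J=q^d-q^{d-1}$. For such $i$ and for $y\in V_d$,
$$v(y^i/x_d^{i+1})\ge\lambda(iJ+q^d)\ge\lambda J^2\ge\lambda q^{2n}.$$
So for large $n$ the part with $d=n$ strictly dominates. ∎

**Proposition 5.** *For all large $m$ there is $a_m\in\mathcal R$ with*
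$$\deg a_m\ll mq^m,\qquad v(a_m)=\frac{q}{q+1}\lambda q^{3m}+O(mq^m).$$

*Proof.* Consider Carlitz's polynomial
$$e_m(X)=\prod_{b\in A,\ \deg b<m}(X-b)=\sum_{i=0}^m\beta_{m,i}X^{q^i}.$$
Here $\beta_{m,i}\in A$ and $\deg\beta_{m,i}\le mq^m$. By (5),
$$\Phi_m:=\sum_{i=0}^m\beta_{m,i}E_{m-i}^{q^i}=\sum_{n\ge0}e_m(\theta^n)\,\varepsilon_n^{q^m}.$$
The element $e_m(\theta^n)$ is zero for $n<m$, and has degree $nq^m$ for $n\ge m$. By Lemma 4, the term of index $n\ge m$ has valuation
$$q^m\big(\lambda q^{2n+1}/(q+1)+O(n)\big).$$
For large $m$ the minimum is attained only at $n=m$.

Take $a_m=\Phi_m\prod_{i=0}^mL_{m-i}^{q^i}$. The product has degree at most $2(m+1)q^m$. This gives the valuation of $a_m$. By (3), $a_m\in\mathcal R$ and $\deg a_m\ll mq^m$. ∎

## 4. A lower bound by counting

**Proposition 6.** *Suppose the values of $u,E,g,h$ at the point have transcendence degree at most $2$ over $K$. Let $S\ge q$. Then every $b\in\mathcal R$ with $\deg b\le S$ that does not vanish at the point satisfies*
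$$v(b)\ll S^3(\log S)^9 .$$

*Proof.* The image of $\mathcal R$ under evaluation is a finitely generated $\mathbb F_q$-algebra of dimension at most $3$. By the growth of its Hilbert function, the values of elements of degree at most $S'$ span an $\mathbb F_q$-space of dimension $O(S'^3)$. Nonzero values with distinct valuations are linearly independent over $\mathbb F_q$. Hence

$(*)$ *$v$ takes $O(S'^3)$ finite values on the elements of degree at most $S'$.*

Put $v_m=v(a_m)$. Choose $m_0$ and $\alpha>1$ such that $\alpha^{-1}q^{3m}\le v_m\le\alpha q^{3m}$ for $m\ge m_0$. We may assume that $V=v(b)$ is large. Let $n$ be minimal with $\alpha^{-1}q^{3n}\ge V$. Then $n>m_0$, $V\le v_n$ and $V\asymp q^{3n}$.

Given a real number $y\in[0,n^4V]$, divide it with remainder by $V,v_{n-1},\dots,v_{m_0}$ in turn. This gives
$$y=iV+\sum_{m=m_0}^{n-1}i_mv_m+y',\qquad 0\le y'<v_{m_0},$$
with integers $0\le i\le n^4$ and $0\le i_m\le v_{m+1}/v_m\le\alpha^2q^3$. The element $b^i\prod_m a_m^{i_m}$ has degree $O(n^4S+nq^n)$. Its valuation lies in $(y-v_{m_0},y]$.

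As $y$ runs over the multiples of $v_{m_0}$, these intervals are disjoint. So $(*)$ gives
$$n^4q^{3n}\ll(n^4S+nq^n)^3 .$$
If $n^3S\le q^n$, the right side is at most $8n^3q^{3n}$, which is impossible for large $n$. Hence $q^n<n^3S$. It follows that $n\ll\log S$ and $V\ll n^9S^3$. ∎

## 5. The size of hyperderivatives

With $P$ running over the monic primes of $A$, put
$$\Pi_n=\prod_PP^{\lfloor n/(q^{\deg P}-1)\rfloor}.$$
The product of all primes of degree $\nu$ has degree at most $q^\nu$. Hence $\deg\Pi_n\le2n\log(n+1)$.

**Proposition 7.** *For $f\in\mathcal R$ and $n\ge0$, we have $\Pi_nD_nf\in\mathcal R$ and*
$$\deg(\Pi_nD_nf)\ll\deg f+n\log(n+q).$$

*Proof.* **Step 1: recursions.** In $K[E,g,h][[Y]]$, put
$$\gamma=\mathcal Tg-g,\qquad \delta=\mathcal T\Delta-\Delta,$$
and, for $j\ge1$,
$$p_j=\ell_j+YD_1\ell_j,\qquad r_j=\mathcal T\ell_j-p_j .$$
By (2), $Y^{q^j}$ divides $r_j$. For $j\ge1$ the coefficients of (1) are killed by $D_1$, so the $p_j$ also satisfy (1). Apply $\mathcal T$ to (1) and subtract. For $j\ge1$ this gives
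$$-(\Delta+\delta)^{q^j}r_j=\delta^{q^j}p_j+\gamma^{q^{j+1}}p_{j+1}+(g+\gamma)^{q^{j+1}}r_{j+1}+[j+2]r_{j+2}.\tag{6}$$
In the same way, $g=-[1]\ell_1$ and the case $j=0$ of (1) give
$$\gamma=YD_1g-[1]r_1,\qquad \delta=YD_1\Delta-\gamma^qp_1-(g+\gamma)^qr_1-[2]r_2.\tag{7}$$

**Step 2: norms.** Let $P$ be a prime or $\infty$. Extend $|\cdot|_P$ to $K(u,E,g,h)$ by the Gauss norm. Define $\rho$ and $\sigma_0,\sigma_1,\dots$ as follows.

- If $P$ is a prime of degree $\nu$, let $\rho=|P|_P^{1/(q^\nu-1)}$ and $\sigma_j=\rho$.
- If $P=\infty$, let $\rho=q^{-2}$ and $\sigma_j=\rho^{q^j}$.

In both cases $\sigma_0=\rho$. The seminorms
$$\Big\|\sum_i s_iY^i\Big\|_n=\max_{i\le n}|s_i|_P\,\rho^i$$
are ultrametric and submultiplicative. We claim that, for all $n$ and all $j\ge1$,
$$\max(1,|[j]|_P)\,\sigma_j\le\sigma_{j-1},\qquad \|p_j\|_n\,\rho^{q^j}\le\sigma_j,\qquad \|e_C(Y)\|_n\le\rho.\tag{8}$$

By (F1), $D_1$ does not increase Gauss norms of polynomials, so $\|p_j\|_n\le|\ell_j|_P$. Recall that $e_C(Y)=\sum_j Y^{q^j}/d_j$, where $d_j=\prod_{i=1}^j[i]^{q^{j-i}}$.

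If $P=\infty$, then (8) follows from $|[j]|=q^{q^j}$ and from $|\ell_j|_\infty\le1$, a consequence of (1). If $P$ is a prime, then $\operatorname{ord}_P[i]$ is $1$ when $\nu\mid i$ and $0$ otherwise. So
$$\operatorname{ord}_PL_j\le\operatorname{ord}_Pd_j=\sum_{1\le i\le j/\nu}q^{j-i\nu}\le\frac{q^j-1}{q^\nu-1}.$$
Since $L_j\ell_j\in\mathcal R$, this proves (8).

**Step 3: induction.** We show that $\|\gamma\|_n,\|\delta\|_n\le\rho$ for all $n$. This is clear for $n=0$. Assume it for $n-1$.

For $j\ge1$ we have $\lfloor n/q^j\rfloor\le n-1$. Therefore
$$\|\gamma^{q^j}\|_n,\ \|\delta^{q^j}\|_n\le\rho^{q^j}.$$
Since $|g|_P=|\Delta|_P=1$, the series $(g+\gamma)^{q^j}$ and $(\Delta+\delta)^{-q^j}$ have seminorm at most $1$.

For large $j$ we have $\|r_j\|_n=0$. Descending induction on $j$, using (6) and (8), gives $\|r_j\|_n\le\sigma_j$ for all $j\ge1$. Then (7) and (8) give $\|\gamma\|_n,\|\delta\|_n\le\rho$.

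**Step 4: conclusion.** From $(\mathcal Th/h)^{q-1}=1+\delta/\Delta$ we get
$$\mathcal Th=h\prod_{i\ge0}(1+\delta/\Delta)^{-q^i}.$$
So $\|\mathcal Th-h\|_n\le\rho$ for all $n$. Moreover
$$\mathcal TE=\frac1{\mathcal Th}\,\frac{d\,\mathcal Th}{dY},\qquad \mathcal Tu=\frac u{1-u\,e_C(Y)}.$$
Thus $\mathcal Tu,\mathcal TE,\mathcal Tg,\mathcal Th$ all have seminorms at most $1$. Since $\mathcal T$ is a $K$-algebra homomorphism,
$$|D_nf|_P\le|f|_P\,\rho^{-n}.$$

At the primes this shows $\Pi_nD_nf\in\mathcal R$. At $\infty$ it bounds the degree of $\Pi_nD_nf$ in $\theta$ by $\deg f+2n+\deg\Pi_n$.

Finally, give $u$ weight $2$. By (F2) and the formula for $\mathcal Tu$, the operator $D_n$ raises the maximal weight by at most $2n$. So the degree of $D_nf$ in $u,E,g,h$ is at most $(q+1)\deg f+2n$. ∎

## 6. Analysis outside a Carlitz lemniscate

This section takes place over $\mathbb C_\infty$ and does not involve the fixed point.

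Let $k\ge1$ and $w=1/x_k$. The map $x\mapsto w$ is a Galois covering of $\mathbb P^1$ of degree $q^k$. Its group is $G=\ker C_{\theta^k}$, acting by translations. It is totally ramified at $x=\infty$. It is étale elsewhere, because $dx_k/dx=\theta^k$.

Consider the affinoid
$$X_k=\{x\in\mathbb P^1:\ |x_k|\ge q^2\}.$$
It is the preimage of the disc $|w|\le q^{-2}$. The $G$-invariant elements of $\mathcal O(X_k)$ are the power series in $w$ that converge on this disc. Let $\|\cdot\|_{X_k}$ be the supremum norm.

**Lemma 8.** *Every $f\in\mathcal R$ defines an element of $\mathcal O(X_k)$ whose expansion at $x=\infty$ is its $u$-expansion. It satisfies $\log\|f\|_{X_k}\le3qk\deg f$.*

*Proof.* Let $x\ne\infty$ lie in $X_k$. For $j<k$ we have $|x_j|<|x_k|$: either $|x_j|\le q$, or the absolute values increase strictly from index $j$ on. So if $\deg c=n\ge k$, then
$$|u_c|=|x_n|^{-1}\le q^{-2q^{n-k}}.$$

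For any $c\ne0$ we have $C_c(x)\in X_k$, since $|C_c(x_k)|\ge|x_k|$. If $|y|\le q^{-k}$, then $|C_{\theta^k}(y)|\le1$, so $y\notin X_k$. Hence $|u_c|\le q^k$.

The series defining $E$, $g$ and $E_1$ therefore converge uniformly on $X_k$. Their norms are at most $q^{2k}$, $q^{q+(q-1)k}$ and $q^{(q+1)k}$. Since $h=-Eg-[1]E_1$, each of $\theta,u,E,g,h$ has norm at most $q^{3qk}$. ∎

For $0\le n<q^k$ with base $q$ digits $n_j$, put $Q_n=\prod_{j<k}x_j^{n_j}$. This is a monic polynomial of degree $n$ in $A[x]$. For $F\in\mathbb C_\infty[[u]]$, let $\mu_n(F)$ be the coefficient of $u^0$ in $Q_nF$.

Then $\mu_n(A[[u]])\subset A$. By triangularity, $\operatorname{ord}_uF\ge q^k$ if and only if $\mu_n(F)=0$ for all $n<q^k$. The point of using $\mu_n$ is that it satisfies much better bounds than the coefficient of $u^n$.

**Lemma 9.** *Let $F\in\mathcal O(X_k)$ have expansion $F_Mu^M+\cdots$ with $F_M\ne0$. Put $B=\|F\|_{X_k}$.*

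(a) *For $n<q^k$, we have $|\mu_n(F)|\le q^{2qk}B$.*

(b) *If $M\ge q^k$, then $|F|\le q^2B|w|$ on $X_k$.*

(c) *If $F$ has order $T\ge0$ at a point of $X_k$ where $w=w_0\ne0$, then*
$$|F_M|^{q^k}\le B^{q^k}q^{2M}(q^2|w_0|)^T.$$

*Proof.* (a) Put $\varphi=uQ_nF$, and let $\operatorname{Tr}\varphi$ be the sum of its $G$-translates. This is a Laurent series in $w$, convergent for $0<|w|\le q^{-2}$.

Residues commute with traces [S, Ch. II, no. 12]. We apply this to $\varphi\,dx_k$, where $dx_k=-\theta^ku^{-2}du=-w^{-2}dw$. It shows that the coefficient of $w$ in $\operatorname{Tr}\varphi$ is $\theta^k\mu_n(F)$.

Where $|w|=q^{-2}$, we have $|u|\le q^k$ and $|Q_n|\le q^{2(q-1)k}$. Cauchy's inequality gives
$$|\mu_n(F)|\le q^{2+2(q-1)k}B\le q^{2qk}B.$$

(b) The function $F/w$ lies in $\mathcal O(X_k)$. The $i$-th elementary symmetric function of its translates is holomorphic on $|w|\le q^{-2}$. It is bounded by $(q^2B)^i$ on the circle $|w|=q^{-2}$, hence on the whole disc. The roots of a monic polynomial whose coefficients satisfy these bounds have absolute value at most $q^2B$.

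(c) The product of the translates of $F$ is holomorphic on the disc and bounded by $B^{q^k}$. It has the form $w^M(1-w/w_0)^TU(w)$, with $U$ holomorphic and $U(0)=F_M^{q^k}$. The supremum norm on a disc is multiplicative. So
$$B^{q^k}\ge q^{-2M}(q^{-2}/|w_0|)^T|U(0)|,$$
as required. ∎

## 7. Proof of Theorem 1

**Step 1: the auxiliary function.** Let $k$ be a large multiple of $4$. Put $N=2q^{k/4}$ and $H=14qkN$.

There are $N^4=16q^k$ monomials $f$ in $u,E,g,h$ of degree less than $N$ in each variable. By Lemmas 8 and 9(a), for $n<q^k$ the element $\mu_n(f)\in A$ has degree at most $2qk+12qkN<H$.

Consider the $\mathbb F_q$-span of the elements $\theta^if$ with $0\le i<H$. By Lemma 3 it has dimension $16Hq^k$. The equations $\mu_n=0$ for $n<q^k$ impose at most $2Hq^k$ linear conditions on it. So there is a nonzero $F\in\mathcal R$ with
$$\deg F\ll kq^{k/4},\qquad M:=\operatorname{ord}_uF\ge q^k .$$

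We need no upper bound for $M$. Define $\kappa\ge k$ by $q^\kappa\le M<q^{\kappa+1}$, and put $B=\|F\|_{X_\kappa}$. By Lemma 8,
$$\deg F\ll\kappa q^{\kappa/4},\qquad \log B\ll\kappa^2q^{\kappa/4}.\tag{9}$$
The leading coefficient $F_M$ is a nonzero element of $A$.

**Step 2: the first nonvanishing derivative.** Let $T$ be the order of vanishing of $F$ at the fixed point. We claim that $D_TF$ does not vanish there, and that
$$T\ll\kappa^2q^{\kappa/4},\qquad v(D_TF)\ge\lambda q^\kappa-O(\kappa^2q^{\kappa/4}).\tag{10}$$

*Case (a).* Nonvanishing holds by the definition of $T$. The map $z\mapsto x$ is étale, so $T$ is also the order of $F$ at $x(z_0)$. By (4), this point lies in $X_\kappa$ and has $|w_0|=q^{-\lambda q^\kappa}$. Since $|F_M|\ge1$, Lemma 9(c) gives
$$T(\lambda q^\kappa-2)\le q^\kappa\log B+2M\le q^\kappa(\log B+2q).$$
With (9), this bounds $T$.

Fix $r\in q^{\mathbb Q}$, independent of $k$, such that the disc $\{z_0-Y/\tilde\pi:|Y|\le r\}$ lies in $\Omega$ and $|x_{j_0}|$ is constant on it. On this disc $|x_\kappa|=q^{\lambda q^\kappa}$. Lemma 9(b) and Cauchy's inequality give
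$$|D_TF(z_0)|\le r^{-T}q^2B\,q^{-\lambda q^\kappa}.$$
This proves (10).

*Case (b).* Lemma 9(c), applied at any finite point of $X_\kappa$, gives $\deg F_M\le\log B+2q$.

Write $F=u^M(u-u_0)^TU(u)$. The coefficients of $U$ are $\mathfrak p$-integral, because exact division by $u-u_0$ preserves integrality. Hence
$$\lambda T\le v(F_M)\le\deg F_M,$$
which bounds $T$.

We have $\mathcal TF=F(\mathcal Tu)$ and $\mathcal Tu=u+u^2Y+\cdots$. Let $\partial^{(i)}$ be the Hasse derivatives with respect to $u$. By the chain rule, $D_TF-u^{2T}\partial^{(T)}F$ is a $K[u]$-linear combination of the $\partial^{(i)}F$ with $i<T$. So $D_TF$ and $u^{2T}\partial^{(T)}F$ have the same nonzero value at $u_0$. The latter series lies in $u^MA[[u]]$. Thus $v(D_TF)\ge\lambda M\ge\lambda q^\kappa$, which proves (10).

**Step 3: the contradiction.** Put $b=\Pi_TD_TF$. By Proposition 7, (9) and (10), we have $b\in\mathcal R$ and, for large $k$,
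$$\deg b\ll\kappa^3q^{\kappa/4},\qquad \tfrac12\lambda q^\kappa\le v(b)<\infty .$$
If the transcendence degree were at most $2$, Proposition 6 would give
$$q^\kappa\ll\kappa^{18}q^{3\kappa/4}.$$
This is false for large $k$, since $\kappa\ge k$. ∎

## 8. Proof of Corollary 2

Part (i) is immediate from Theorem 1.

(ii) Write the module as $\phi_\theta=\theta+\alpha\tau+\beta\tau^2$ with $\alpha,\beta\in\overline K$, and put $z=\omega_1/\omega_2$. We use Gekeler's formulas for the lattice $A+Az$ ([G1, G2]; see also [P1, §§2–3]). After rescaling the lattice by $\omega_2$, they read
$$g(z)=\alpha\Big(\frac{\omega_2}{\tilde\pi}\Big)^{q-1},\qquad \Delta(z)=\beta\Big(\frac{\omega_2}{\tilde\pi}\Big)^{q^2-1},\qquad E(z)=h(z)\Big(\frac{\tilde\pi}{\omega_2}\Big)^{q}\frac{\eta_2}{\tilde\pi}.$$
So $u(z),E(z),g(z),h(z)$ are algebraic over the field generated over $K$ by the three numbers in (ii). Theorem 1 shows that these three are independent.

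(iii) The lattice $A+Az$ has complex multiplication. It is therefore homothetic to the period lattice of a module over $\overline K$, with $\omega_1/\omega_2=z$.

By [CP, Theorem 1.2.2], the periods and quasi-periods of a rank $r$ module over $\overline K$ with endomorphism ring of rank $s$ have transcendence degree $r^2/s$. So $\mathcal K=\overline K(\omega_1,\omega_2,\eta_1,\eta_2)$ has transcendence degree $2$. It contains $\tilde\pi$, by the Legendre relation $\omega_1\eta_2-\omega_2\eta_1\in\overline K^\times\tilde\pi$ [G2, Theorem 6.2].

By (ii), $e_C(\tilde\pi z)$ is transcendental over $\mathcal K$. Since $\tilde\pi$ is transcendental over $K$ [W], part (iii) follows. ∎

At such a point $E(z),g(z),h(z)$ lie in $\mathcal K$. So the transcendence degree in Theorem 1(a) is exactly $3$ there.

## References

[ADR] M. Ably, L. Denis, F. Recher, *Transcendance de l'invariant modulaire en caractéristique finie*, Math. Z. 231 (1999).

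[BP1] V. Bosser, F. Pellarin, *Hyperdifferential properties of Drinfeld quasi-modular forms*, Int. Math. Res. Not. (2008); arXiv:math/0703842.

[BP2] V. Bosser, F. Pellarin, *Drinfeld A-quasi-modular forms*, arXiv:1005.0098.

[BP3] V. Bosser, F. Pellarin, *Hankel-type determinants and Drinfeld quasi-modular forms*, arXiv:1110.0286.

[CG] Y.-T. Chen, O. Gezmiş, *On special values of meromorphic Drinfeld modular forms of arbitrary rank at CM points*, arXiv:2512.04490.

[CP] C.-Y. Chang, M. Papanikolas, *Algebraic independence of periods and logarithms of Drinfeld modules*, J. Amer. Math. Soc. 25 (2012); arXiv:1005.5120.

[D] S. Dion, *Un théorème de transcendance en caractéristique finie*, J. Théor. Nombres Bordeaux 15 (2003), 57–82.

[G1] E.-U. Gekeler, *On the coefficients of Drinfeld modular forms*, Invent. Math. 93 (1988).

[G2] E.-U. Gekeler, *Quasi-periodic functions and Drinfeld modular forms*, Compositio Math. 69 (1989).

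[MN] A. Maurischat, C. Namoijam, *Algebraic independence of periods of Anderson modules and their hyperderivatives*, arXiv:2609.24699.

[N] Yu. V. Nesterenko, *Modular functions and transcendence questions*, Sb. Math. 187 (1996).

[P1] F. Pellarin, *Estimating the order of vanishing at infinity of Drinfeld quasi-modular forms*, J. reine angew. Math. 687 (2014); arXiv:0907.4507.

[P2] F. Pellarin, *τ-recurrent sequences and modular forms*, arXiv preprint, May 2011.

[Ph] P. Philippon, *Indépendance algébrique et K-fonctions*, J. reine angew. Math. 497 (1998).

[S] J.-P. Serre, *Algebraic Groups and Class Fields*, Springer, 1988.

[T] A. Thiery, *Indépendance algébrique des périodes et quasi-périodes d'un module de Drinfeld*, in *The Arithmetic of Function Fields*, de Gruyter, 1992.

[W] L. I. Wade, *Certain quantities transcendental over GF(pⁿ, x)*, Duke Math. J. 8 (1941).
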